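\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Min}{\operatorname{Min}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
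\newcommand{\cT}{\mathcal{T}}

\title{Betti Numbers, Thin Parts, and Benjamini-Schramm Convergence to an Arbitrary Universal Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that if closed Riemannian manifolds Benjamini-Schramm converge to a common universal cover, then their normalized Betti numbers converge in every degree to the normalized $L^2$-Betti numbers. There is \emph{no} assumption on the curvature, the injectivity radius, or the topology of the cover. The main step bounds the cohomology of the thin part by its volume. This is done by passing to the isometry group of the cover and proving a local form of Gromov's Betti number estimate for locally symmetric orbifolds with twisted coefficients. For manifolds without focal points with $\sec\geq-1$ and $-Ric\geq\delta g$, we deduce that the limit vanishes in all degrees $k\leq\delta/2$.
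\end{abstract}

\tableofcontents

\section{Introduction}

Let $M^n=\Gamma\backslash X$ be a closed Riemannian manifold with universal cover $(X,g)$. Write $b_k(M)$ for its real Betti numbers and $b_k^{(2)}(M)$ for its $L^2$-Betti numbers, and set
\[
\tilde b_k(M):=\frac{b_k(M)}{\Vol(M)},\qquad \beta_k^{(2)}(X):=\frac{b^{(2)}_k(M)}{\Vol(M)}.
\]
The second ratio depends only on $X$, and it vanishes exactly when $X$ carries no nonzero $L^2$-harmonic $k$-form. L\"uck \cite{Luck} proved that $\tilde b_k$ tends to $\beta_k^{(2)}(X)$ along a tower of finite regular covers whose groups have trivial intersection, and Farber \cite{Farber} relaxed the regularity. The following notion makes sense for manifolds which need not cover a common base.

\begin{define}\label{BSdef}
For $x\in M$, let $s(x)$ be half the length of a shortest noncontractible loop based at $x$. Put
\[
M_{<R}:=\{s<R\},\qquad M_{\geq R}:=\{s\geq R\},\qquad \rho(M,R):=\frac{\Vol(M_{<R})}{\Vol(M)}.
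\]
Closed manifolds $M_l$ with universal cover $X$ \emph{Benjamini-Schramm converge} (BS-converge) to $X$ if $\rho(M_l,R)\to0$ for each $R>0$. They are \emph{uniformly discrete} if their injectivity radii have a positive lower bound.
\end{define}

One often uses the injectivity radius in place of $s$. Since $\inj\leq s$, convergence in that sense implies convergence in ours. The two agree when $X$ has no conjugate points.

Abert \emph{et al.} \cite{ABB} extended L\"uck's theorem to uniformly discrete BS-convergent sequences when $X$ is a symmetric space of noncompact type, and to all such sequences when $X$ is real hyperbolic. Abert, Bergeron, Biringer and Gelander \cite{ABBG} proved convergence of $\tilde b_k$ without uniform discreteness in two settings: pinched negative curvature with $n\neq3$, and real analytic metrics of bounded nonpositive curvature with no Euclidean factor. They also allow finite volume manifolds and more general limits. For any contractible $X$, Carderi \cite{Car} showed that $\liminf\tilde b_k(M_l)\geq\beta_k^{(2)}(X)$, and that $\tilde b_k(M_l)\to\beta_k^{(2)}(X)$ if the sequence is uniformly discrete.

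Di Cerbo and Stern allow curvature of both signs, provided the injectivity radius does not decay too fast. They call a sequence \emph{weakly uniformly discrete} if $(1+1/\inj(M_l))^n\rho(M_l,R_l)\to0$ for some $R_l\to\infty$.

\begin{theorem}[Di Cerbo-Stern \cite{DS2}]\label{DS}
Suppose that $X$ has no conjugate points, that $|\sec_g|\leq1$, and that $-Ric_g\geq\delta g$ with $\delta>4k^2$. Then $\tilde b_k(M_l)\to0$ along every weakly uniformly discrete sequence converging to $X$.
\end{theorem}

In this paper, we determine the limit with none of these hypotheses.

\begin{theorem}\label{main}
Let $(M_l)_l$ be closed Riemannian manifolds which BS-converge to their common universal cover $X$. Then for every $k$,
\[
\lim_{l\to\infty}\tilde b_k(M_l)=\beta_k^{(2)}(X).
\]
Moreover, there is a constant $C$ depending only on $X$ such that
\[
\big|\tilde b_k(M_l)-\beta_k^{(2)}(X)\big|\leq C\Big(\rho(M_l,R)+\frac{1}{\log R}\Big)
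\]
whenever $R\geq C$ and $\rho(M_l,R)<1$.
\end{theorem}

Thus $\tilde b_k(M_l)\to0$ if and only if $X$ has no nonzero $L^2$-harmonic $k$-form. Under the curvature assumptions of Theorem \ref{DS}, this $L^2$ vanishing is the statement of \cite[Theorem 122]{DS1}. Granting that theorem (see Remark \ref{caveat}), weak uniform discreteness can be deleted from Theorem \ref{DS}.

When $X$ has no focal points, for instance when $\sec_g\leq0$, we give an independent vanishing argument. It enlarges the range of degrees from $k<\sqrt\delta/2$ to $k\leq\delta/2$.

\begin{theorem}\label{ricci}
Suppose that $X^n$ has no focal points, that $\sec_g\geq-1$, and that $-Ric_g\geq\delta g$ with $\delta>0$. If closed manifolds $M_l$ BS-converge to $X$ and $2k\leq\delta$, then
\[
\lim_{l\to\infty}\tilde b_k(M_l)=\lim_{l\to\infty}\tilde b_{n-k}(M_l)=0.
\]
\end{theorem}

Hyperbolic manifolds of dimension $2k$ have $\delta=2k-1$ and a nonzero limit in degree $k$, so this threshold is within one of the best possible. The proof of Theorem \ref{main} also gives a version of Gromov's linear bound \cite{BGS} for every universal cover.

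\begin{theorem}\label{linear}
For every $X$ and $r>0$ there is a constant $C$ such that $\sum_kb_k(M)\leq C\,\Vol(M)$ for every closed manifold $M$ with universal cover $X$ and $M_{\geq r}\neq\emptyset$.
\end{theorem}

The last condition cannot be omitted, as products with a short circle show.

As in \cite{ABBG} and \cite{DS2}, we treat the thick and thin parts separately. Section \ref{thick} handles the thick part, using L\"uck's integrality argument. For contractible $X$, a qualitative result of this kind is in \cite{Car}. The new ingredient concerns the thin part, whose topology is not controlled by curvature bounds alone \cite[\S11.1]{BGS}. Instead, we use the fact that all the deck groups are lattices in one Lie group, the point of view of Farb and Weinberger \cite{FW}. This leads to locally symmetric orbifolds with twisted coefficients, which we study in Section \ref{symmetric}. The induction over singular submanifolds used there goes back to Gromov \cite[\S13]{BGS}. It was extended to orbifolds by Samet \cite{Samet} and localized to the thin part in \cite{ABBG}. We need all three features at once (torsion, localization, and twisted coefficients), and we give a complete proof. Section \ref{general} proves Theorems \ref{main} and \ref{linear}, and Section \ref{negative} proves Theorem \ref{ricci}.

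We treat only closed manifolds, and our constants depend on $X$. The error $1/\log R$ is weaker than the rates given in \cite{DS2} under curvature assumptions. For contractible $X$ admitting a BS-convergent sequence, Theorem \ref{main} makes the vanishing of the limit for all $k\neq n/2$ equivalent to the Singer conjecture for its closed quotients. We do not prove that conjecture.

\section{Dimension Estimates on the Thick Part}\label{thick}

From now on, $X^n$ is simply connected and $M=\Gamma\backslash X$ is a closed manifold. The letters $C,c$ denote positive constants independent of $M$ and $R$, and $b(\cdot)$ is the sum of the real Betti numbers. The function $s$ is $1$-Lipschitz.

The isometry group $G$ of $X$ is a Lie group acting properly, and $\Gamma$ is a cocompact lattice in it. In particular, $G$ is unimodular and $X$ has bounded geometry. Fix a Haar measure, a compact set $D\subset X$ with $GD=X$, and a function $0\leq\psi\in C_c(X)$ with $\int_G\psi(g^{-1}x)\,dg=1$ for all $x$. Unfolding gives, for $\Gamma$-invariant $u\geq0$,
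\begin{equation}\label{unfold}
\int_Mu=\int_X\psi(x)\int_{\Gamma\backslash G}u(gx)\,dg\,dx.
\end{equation}
Hence the average over $M$ of a $G$-invariant function does not depend on $M$.

\subsection{Smoothing Operators}

Fix an even Schwartz function $\phi$ with $0\leq\phi\leq1$ and $\phi(0)=1$, whose Fourier transform is supported in $[-1,1]$. For $r\geq1$, put $Q_r:=\phi(r\sqrt\Delta)$, where $\Delta$ is the Hodge Laplacian. This operator commutes with $d$. By finite propagation speed \cite{CGT}, its kernel is supported within distance $r$ of the diagonal. Thus at points of $M$ with $s>r$, the diagonal values of the kernels of $Q_r^2$ and $\Delta Q_r^2$ agree with those on $X$.

On $X$, the Sobolev inequality bounds the kernel of a function $\chi(\Delta)$ by $C\sup_\lambda(1+\lambda)^n|\chi(\lambda)|$. Therefore, on $k$-forms on $X$,
\begin{equation}\label{kernel}
0\leq q_r(x):=\tr Q_r^2(x,x)\leq C,\qquad 0\leq\tr(\Delta Q_r^2)(x,x)\leq Cr^{-2}.
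\end{equation}
Let $\tau(r)$ be the average of $q_r$ over $M$, which does not depend on $M$. The analytic definition of $L^2$-Betti numbers and dominated convergence give
\begin{equation}\label{tau}
\tau(r)\geq\beta_k^{(2)}(X),\qquad\lim_{r\to\infty}\tau(r)=\beta_k^{(2)}(X).
\end{equation}

\subsection{Triangulations}

We use the following theorem (\cite{Bow}; see also \cite{BDG}). A closed Riemannian manifold has a smooth triangulation whose simplices have diameter at most $1$ and are bilipschitz to the standard simplex. The bilipschitz constant depends only on the dimension, a two-sided curvature bound, and a lower bound for the injectivity radius.

\begin{lemma}\label{triang}
The manifold $M$ has a smooth triangulation $\cT$ whose simplices have diameter at most $1$, with at most $C$ simplices at each vertex. For each $\eta>0$, every simplex meeting $M_{\geq\eta}$ is $C(\eta)$-bilipschitz to the standard simplex.
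\end{lemma}

\begin{proof}
Let $s_1=\min(s,1)$. The balls $B(x,cs_1(x))$ are isometric to small balls in $X$. Using a partition of unity for a Whitney cover by such balls, we smooth $s_1$ to a function $u\leq1$ with
\[
cs_1\leq u\leq Cs_1,\qquad|\nabla u|\leq C,\qquad|\nabla^2u|\leq C/u.
\]
The metric $g'=u^{-2}g\geq g$ has bounded curvature, and its unit balls have volume at least $c$. So its injectivity radius is at least $c$ \cite{CGT}. Triangulate $(M,g')$ by the theorem above. Volume comparison bounds the number of simplices at a vertex. Since $|d\log u|_{g'}\leq C$, the function $u$ varies by a bounded factor on each simplex, and the last claim follows.
\end{proof}

Let $I$ be the map integrating forms over simplices, and let $W$ be the Whitney map from cochains to piecewise smooth forms. Both commute with $d$. Dupont \cite{Dup} constructs an operator $P$ on piecewise smooth forms such that
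\begin{equation}\label{dupont}
IW=1,\qquad 1-WI=dP+Pd.
\end{equation}
These operators act simplex by simplex through universal formulas. The operator $P$ is a finite sum of products of Whitney forms with iterated radial homotopy operators, so it is bounded in the supremum norm on the standard simplex.

Give cochains the $\ell^2$ norm. Then $W$ is bounded into $L^2$ on simplices meeting $M_{\geq\eta}$. If $\omega$ is supported in $M_{\geq5}$, then $|Q_1\omega(x)|\leq C\|\omega\|_{L^2(B(x,1))}$. Summing over simplices gives
\begin{equation}\label{bounded}
\|IQ_1\omega\|+\|PQ_1\omega\|\leq C\|\omega\|.
\end{equation}

\subsection{Counting Harmonic Cochains}

The next proposition reduces Theorem \ref{main} to a statement about the thin part.

\begin{proposition}\label{thickprop}
Fix $0<\epsilon_1<R_0$ and $C_0>0$. Suppose that there is an open set $V\subset M$ with
\begin{equation}\label{thinhyp}
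M_{<\epsilon_1}\subset V\subset M_{<R_0},\qquad b(V)\leq C_0\Vol(M_{<R_0}).
\end{equation}
Then there is $C=C(X,\epsilon_1,R_0,C_0)$ such that for all $R\geq C$,
\[
\tau(R/4)-C\rho(M,R)-\frac{C}{\log R}\ \leq\ \tilde b_k(M)\ \leq\ \tau(\sqrt R)+C\rho(M,R)+\frac CR.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Removing the thin part.} Let $K$ be the union of the closed $n$-simplices of $\cT$ that meet $M_{\geq\epsilon_1}$. Each of them has volume at least $c$. So $K$ has at most $C\Vol(M)$ simplices, and at most $C\Vol(M_{<t+1})$ of its $n$-simplices meet $M_{<t}$.

Let $L$ be the union of the other $n$-simplices, and let $L'$ be the union of all $n$-simplices meeting $M_{<R_0}$. Then $L\subset V\subset L'$. The simplices of $L\cap K$, and those of $L'$ not in $L$, number at most $C\Vol(M_{<R_0+1})$. The map $H_*(L)\to H_*(L')$ factors through $H_*(V)$, so $b(L)\leq b(V)+\dim H_*(L',L)$. By excision, for $R\geq R_0+1$,
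\begin{equation}\label{MK}
|b_k(M)-b_k(K)|\leq\dim H_*(L,L\cap K)\leq C\Vol(M_{<R}).
\end{equation}

\emph{Step 2: The upper bound.} Let $Z$ be the space of harmonic $k$-cochains of $K$ that vanish on all faces of the $n$-simplices of $K$ meeting $M_{<R-1}$. Then
\[
\dim Z\geq b_k(K)-C\Vol(M_{<R}).
\]
Extended by zero, each $z\in Z$ is closed and coclosed on all of $\cT$, and $Wz$ is supported in $M_{\geq R-1}$. Put $\alpha_z:=Q_{R/4}Wz$. This form is supported in $M_{\geq R/2}$.

The smooth closed form $Q_1\alpha_z$ has the same harmonic projection as $Wz$, so $IQ_1\alpha_z$ is cohomologous to $z$. Since $z$ is coclosed, \eqref{bounded} gives
\[
\|z\|^2=\langle IQ_1\alpha_z,z\rangle\leq C\|\alpha_z\|\,\|z\|.
\]
Thus $z\mapsto\alpha_z$ is injective, and by the spectral theorem
\[
\langle\Delta\alpha_z,\alpha_z\rangle\leq CR^{-2}\|Wz\|^2\leq CR^{-2}\|\alpha_z\|^2.
\]
As $\phi(t)^2\geq1-Ct^2$, we get $\|Q_{\sqrt R}\,\alpha_z\|^2\geq(1-C/R)\|\alpha_z\|^2$. Sum this over an orthonormal basis of the space of the $\alpha_z$. The sum is at most the squared Hilbert-Schmidt norm of $Q_{\sqrt R}$ on forms supported in $M_{\geq R/2}$, so
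\[
(1-C/R)\dim Z\leq\int_{M_{\geq R/2}}q_{\sqrt R}\leq\tau(\sqrt R)\Vol(M).
\]
With \eqref{MK}, this proves the upper bound.

\emph{Step 3: Almost harmonic forms.} Let $\Omega=\{s>R/2\}$, and let $\Delta_\Omega$ be the Friedrichs extension of $\Delta$ on $k$-forms compactly supported in $\Omega$. Put $\lambda=1/R$, and let $\mathcal H$ be the span of the eigenforms of $\Delta_\Omega$ with eigenvalue at most $\lambda$.

Consider $T=Q_{R/4}\mathbf 1_{M_{\geq R}}Q_{R/4}$. It satisfies $0\leq T\leq1$, and its range consists of smooth forms compactly supported in $\Omega$. Computing in an eigenbasis of $T$ gives
\[
\lambda\tr T-\tr(\Delta T)\leq\tr(\lambda-\Delta_\Omega)_+\leq\lambda\dim\mathcal H.
\]
By \eqref{kernel}, it follows that
\begin{equation}\label{Hdim}
\dim\mathcal H\geq\big(\tau(R/4)-C\rho(M,R)-C/R\big)\Vol(M).
\end{equation}

\emph{Step 4: The lower bound.} Let $\alpha\in\mathcal H$ have norm $1$, and put $z=IQ_1\alpha$. The norms of $d\alpha$, $d^*\alpha$ and $\alpha-Q_1\alpha$ are at most $C\sqrt\lambda$. Hence $\|z\|\leq C$ and $\|dz\|\leq C\sqrt\lambda$. By \eqref{dupont} and \eqref{bounded}, for large $R$,
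\[
\langle Wz,\alpha\rangle=\langle Q_1\alpha,\alpha\rangle-\langle PQ_1\alpha,d^*\alpha\rangle-\langle PQ_1d\alpha,\alpha\rangle\geq\tfrac12.
\]
Suppose that $z$ is orthogonal to all eigenvectors of the combinatorial Laplacian $\Delta_K$ with eigenvalue at most $\kappa$. The Hodge decomposition on $K$ then gives $z=dz_1+z_2$ with $\|z_1\|\leq\kappa^{-1/2}\|z\|$ and $\|z_2\|\leq\kappa^{-1/2}\|dz\|$. Since $\alpha$ is supported in the interior of $K$,
\[
\langle Wz,\alpha\rangle=\langle Wz_1,d^*\alpha\rangle+\langle Wz_2,\alpha\rangle\leq C\sqrt{\lambda/\kappa}.
\]
This is a contradiction if $\kappa=C_1\lambda$ for a large fixed $C_1$. So $\Delta_K$ has at least $\dim\mathcal H$ eigenvalues in $[0,C_1/R]$ in degree $k$.

Now $\Delta_K$ is a symmetric integer matrix of norm at most $C$ and size at most $C\Vol(M)$. The product of its nonzero eigenvalues is a positive integer. So at most $C\Vol(M)/\log R$ of them lie in $(0,C_1/R]$, and
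\[
b_k(K)\geq\dim\mathcal H-C\Vol(M)/\log R.
\]
Combine this with \eqref{MK} and \eqref{Hdim}.
\end{proof}

\section{Locally Symmetric Orbifolds}\label{symmetric}

Suppose that a discrete group $\Lambda$ acts on a space $Z$, and that $\cE$ is a finite dimensional real $\Lambda$-module. We write $b_\Lambda(Z;\cE)$ for the total dimension of the equivariant cohomology $H^*(E\Lambda\times_\Lambda Z;\cE)$, and $b(\Lambda;\cE)$ when $Z$ is a point. This number is unchanged by equivariant maps which are weak homotopy equivalences. It does not decrease on passing to a subgroup of finite index. For a $\Lambda$-complex, it is at most the sum over orbits of cells of the corresponding numbers for their stabilizers, with coefficients twisted by orientations.

If $\Lambda$ is virtually polycyclic of Hirsch length $h$, then the Wang sequence and induction give
\begin{equation}\label{poly}
b(\Lambda;\cE)\leq2^h\dim\cE.
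\end{equation}

\subsection{Lattices in Lie Groups}

Let $G_0$ be a connected Lie group. Divide its Lie algebra by the solvable radical and then by the compact simple ideals, and call the result $\fs$. Let $A$ be the kernel of the natural surjection $p:G_0\to\Inn(\fs)$. The following lemma is classical; see \cite{Geng} for a careful discussion of the compact factors.

\begin{lemma}\label{lattice}
The group $A$ is compactly generated. If $\Gamma_0$ is a cocompact lattice in $G_0$, then $p(\Gamma_0)$ and $\Gamma_0\cap A$ are cocompact lattices in $\Inn(\fs)$ and $A$. Moreover, $\Gamma_0\cap A$ is virtually polycyclic of Hirsch length at most $\dim G_0$.
\end{lemma}

\begin{proof}
Let $Q$ be the solvable radical of $G_0$ and $A_0$ the identity component of $A$. Then $A_0/Q$ is compact. The group $A/A_0$ is the center of the semisimple group $G_0/A_0$, so it is finitely generated abelian.

By Auslander's theorem \cite[Theorem 8.24]{Rag}, the closure of the image of a discrete subgroup in $G_0/Q$ has solvable identity component. The same therefore holds in $G_0/A_0$. By Borel density, the image of $\Gamma_0$ in $G_0/A_0$ is then discrete, and so is its image in the adjoint group \cite[Chapter V]{Rag}. This proves the assertion about lattices.

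Auslander's theorem also places a finite index subgroup of $\Gamma_0\cap A_0$ in a connected solvable Lie group, so this subgroup is polycyclic \cite[Chapter III]{Rag}. Thus $\Gamma_0\cap A$ is virtually polycyclic. It acts properly on the quotient of $G_0$ by a maximal compact subgroup. That quotient is a contractible manifold, whose dimension bounds the Hirsch length.
\end{proof}

\subsection{Short Elements}

Fix $N$. In the rest of this section, $\fs$ is a real semisimple Lie algebra of dimension at most $N$ with no compact ideal, and $\Lambda<\Aut(\fs)$ is a cocompact lattice, possibly with torsion. There are finitely many such $\fs$, and all constants depend only on $N$.

Let $Y$ be the symmetric space of $\fs$, with the metric given by the Killing form $B$. If $\fs=0$, it is a point of volume $1$. A point $y\in Y$ is a Cartan involution $\theta_y$, with $(-1)$-eigenspace $\fp_y$. For $v\in\fs$, write $\exp v=e^{\ad v}$ and
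\[
|v|_y^2:=-B(v,\theta_yv),\qquad\|v\|:=\inf_y|v|_y.
\]
Thus $|v|_y$ is the Hilbert-Schmidt norm of $\ad v$ at $y$. Along a geodesic $\exp(tx)y$ with $x\in\fp_y$, its square is $\sum_\mu e^{-2t\mu}|v_\mu|_y^2$, where the $v_\mu$ are the components of $v$ in the eigenspaces of $\ad x$. So $|v|^2_y$ is convex in $y$, and $\log|v|_y$ is $1$-Lipschitz for $v\neq0$.

If $v$ is semisimple, then $\|v\|^2$ is the sum of the squared moduli of the eigenvalues of $\ad v$. It is attained exactly on $\Min(v):=\{y:[v,\theta_yv]=0\}$. A commuting set $\Sigma$ of semisimple elements lies in a Cartan subalgebra, and this subalgebra is stable under some $\theta_y$. So $\Min(\Sigma):=\bigcap_{v\in\Sigma}\Min(v)$ is nonempty. If $\fz(\Sigma)$ denotes the centralizer and $y_0\in\Min(\Sigma)$, then
\begin{equation}\label{minset}
\Min(\Sigma)=\{y:\theta_y\fz(\Sigma)=\fz(\Sigma)\}=\exp\big(\fz(\Sigma)\cap\fp_{y_0}\big)y_0.
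\end{equation}

Choose $\epsilon=\epsilon(N)\in(0,1/10)$ so small that the following hold for all $\fs$ and $\Lambda$.
\begin{itemize}
\item[(Z)] For each $y$, the elements $v$ with $\exp v\in\Lambda$ and $|v|_y<2\epsilon$ are semisimple and commute.
\item[(KM)] There is a point $y$ at which every $v\neq0$ with $\exp v\in\Lambda$ has $|v|_y\geq\epsilon$.
\end{itemize}
Statement (KM) is the Kazhdan-Margulis theorem \cite[Chapter XI]{Rag}. For (Z), the Zassenhaus lemma \cite[Theorem 8.16]{Rag} puts the elements $\exp v$ in a connected nilpotent subgroup. They are semisimple because $\Lambda$ is cocompact, so they are central in that subgroup. Finally, $\ad v$ is the principal logarithm of $\exp v$, and hence is a polynomial in it.

Define the short elements and the thin sets by
\begin{gather*}
\cL:=\{v\neq0:\exp v\in\Lambda,\ \|v\|<\epsilon\},\\
U_v(t):=\{y:|v|_y<t\},\qquad Y(t):=\bigcup_{v\in\cL}U_v(t).
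\end{gather*}
The map $\exp$ is injective on $\cL$, and the convex sets $U_v(t)$ form a locally finite family. We also use the following packing fact, which holds by compactness and homogeneity.
\begin{itemize}
\item[(P)] If a discrete group $\Lambda'<\Aut(\fs)$ contains no $\exp v$ with $0<|v|_y<\epsilon$, then at most $C$ of its elements move $y$ by at most $2$. In particular, the image of $B(y,1/4)$ in $\Lambda'\backslash Y$ has volume at least $c$.
\end{itemize}

Let $\cF$ be the family of sets $\Min(\Sigma)$, where $\Sigma\subset\cL$ is nonempty and commuting. For $F\in\cF$, put
\[
\cL^F:=\{v\in\cL:F\subset\Min(v)\}.
\]
This is a finite commuting set, and $F=\Min(\cL^F)$. The subsets of a Cartan subalgebra have at most $2^N$ different centralizers. So (Z) and \eqref{minset} give a multiplicity bound.
\begin{itemize}
\item[(M)] For each $y$, the subsets $\Sigma$ of $\{v\in\cL:|v|_y<2\epsilon\}$ have at most $2^N$ different sets $\Min(\Sigma)$. In particular, $y$ lies in at most $2^N$ members of $\cF$.
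\end{itemize}
The family $\cF$ is locally finite and $\Lambda$-invariant. So it has finitely many orbits, and the stabilizer $\Lambda_F$ acts cocompactly on $F$.

Let $F=\Min(\Sigma)$, and let $\fh$ be the sum of the noncompact simple ideals of the reductive algebra $\fz(\Sigma)$. Then $\dim\fh<\dim\fs$. The algebra $\fh$ depends only on $F$, since it is the derived algebra of the Lie algebra generated by $T_yF\subset\fp_y$. We have $F=E\times\bar F$, where $E$ is Euclidean and $\bar F$ is the symmetric space of $\fh$. Give $\bar F$ the Killing metric of $\fh$. The projection $F\to\bar F$ is $1$-Lipschitz, because $B$ dominates the Killing form of $\fh$ on $\fh\cap\fp_y$.

Let $\Lambda^F$ and $\bar\Lambda_F$ be the kernel and the image of $\Lambda_F\to\Aut(\fh)$. By Lemma \ref{lattice}, applied to the identity component of $\mathrm{Isom}(E)\times\Aut(\fh)$, the group $\bar\Lambda_F$ is a cocompact lattice. The group $\Lambda^F$ acts properly on $E$, so it is virtually polycyclic of Hirsch length at most $N$ by Bieberbach's theorem. Put
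\[
\nu(F):=\Vol(\bar\Lambda_F\backslash\bar F).
\]

\subsection{A Volume Inequality}

The next lemma is the main geometric estimate.

\begin{lemma}\label{volume}
We have $\displaystyle\sum_{F\in\Lambda\backslash\cF}\nu(F)\leq C\,\Vol(\Lambda\backslash Y(2\epsilon))$.
\end{lemma}

\begin{proof}
We use induction on $\dim\fs$, the case $\fs=0$ being empty. Call $F\in\cF$ \emph{exposed} if there are $w\in\cL$ and $z\in Y$ with
\[
\Min(w)=F,\qquad|w|_z=\epsilon=\min_{u\in\cL^F}|u|_z.
\]

\emph{Step 1: The inequality holds for the sum over exposed $F$.} Let $Y_F$ be the union of the sets $U_v(2\epsilon)$ with $v\in\cL$ and $\Min(v)=F$. By (M),
\[
\sum_{F\in\Lambda\backslash\cF}\Vol(\Lambda_F\backslash Y_F)\leq2^N\Vol(\Lambda\backslash Y(2\epsilon)).
\]
So it suffices to prove that $\Vol(\Lambda_F\backslash Y_F)\geq c\,\nu(F)$ for exposed $F$.

Let $\pi:Y\to F\to\bar F$ be the nearest point projection followed by the projection to the factor. It is $1$-Lipschitz. Let $H$ be the connected group with Lie algebra $\fh$. It fixes each element of $\cL^F$, so it preserves $Y_F$. It commutes with $\Lambda^F$, and it is transitive on $\bar F$. Since $\pi$ is $H$-equivariant, it pushes the volume of $\Lambda^F\backslash Y_F$ forward to a multiple $m$ of the volume of $\bar F$. Consequently,
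\[
\Vol(\Lambda_F\backslash Y_F)=m\,\nu(F).
\]

We claim that $\Lambda^F$ contains no $\exp u$ with $0<|u|_z<\epsilon$. Such a $u$ would lie in $\cL$, and by (Z) it would lie in $\fl=\fz(w)$. It would commute with the center of $\fl$. It would also commute with $\fh$, because $\exp u$ acts trivially on $\fh$. So for $y\in\Min(\{u,w\})$, it would commute with $\fl\cap\fp_y$. By \eqref{minset}, this gives $F\subset\Min(u)$, that is, $u\in\cL^F$. This contradicts the choice of $z$.

By (P), the image of $B(z,1/4)$ in $\Lambda^F\backslash Y$ has volume at least $c$. This ball lies in $U_w(2\epsilon)\subset Y_F$, and $\pi$ maps it into a ball of radius $1/4$. Hence $m\geq c$.

\emph{Step 2: Every $F\in\cF$ lies in an exposed member.} The continuous function $z\mapsto\min_{u\in\cL^F}|u|_z$ is less than $\epsilon$ on $F$. By (KM), it is at least $\epsilon$ somewhere. So it equals $\epsilon$ at some $z$, where the minimum is attained by some $w$. Then $F_1=\Min(w)$ contains $F$, and $w\in\cL^{F_1}\subset\cL^F$. Thus $F_1$ is exposed.

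\emph{Step 3: The members inside a given one.} Fix $F_1=\Min(w)=E_1\times\bar F_1$, with associated semisimple algebra $\fh_1$. Let $F\subsetneq F_1$ belong to $\cF$. Then $w\in\cL^F$, so each $v\in\cL^F$ lies in $\fz(w)$. Let $\bar v$ be its component in $\fh_1$.

The elements $\bar v$ commute, and $\exp\bar v\in\bar\Lambda_{F_1}$. The eigenvalues of $\ad\bar v$ on $\fh_1$ are among those of $\ad v$, so $\|\bar v\|<\epsilon$ in $\fh_1$. For $y\in F_1$, the involution $\theta_y$ preserves the center of $\fz(w)$ and fixes its compact simple ideals pointwise. Hence $[v,\theta_yv]=[\bar v,\theta_y\bar v]$. It follows that $F=E_1\times F'$, where
\[
F'=\Min(\{\bar v:v\in\cL^F\})\subsetneq\bar F_1
\]
belongs to the family $\cF$ of the lattice $\bar\Lambda_{F_1}$.

The spaces $F$ and $F'$ have the same non-Euclidean factor. The stabilizer of $F'$ in $\bar\Lambda_{F_1}$ is the image of $\Lambda_F\cap\Lambda_{F_1}\subset\Lambda_F$, so $\nu(F)\leq\nu(F')$. The map $F\mapsto F'$ is injective on $\Lambda_{F_1}$-orbits. By the inductive hypothesis for $\fh_1$, the sum of $\nu(F)$ over the $\Lambda_{F_1}$-orbits of members $F\subset F_1$ is at most $C\nu(F_1)$.

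Sum this over representatives $F_1$ of the exposed orbits, and apply Steps 1 and 2.
\end{proof}

\subsection{Cohomology of the Thin Part}

\begin{proposition}\label{gromov}
For every finite dimensional real $\Lambda$-module $\cE$,
\begin{align}
b_\Lambda(Y(\epsilon);\cE)&\leq C\dim\cE\cdot\Vol(\Lambda\backslash Y(2\epsilon)),\label{local}\\
b(\Lambda;\cE)&\leq C\dim\cE\cdot\Vol(\Lambda\backslash Y).\label{global}
\end{align}
\end{proposition}

\begin{proof}
We prove both inequalities together by induction on $\dim\fs$. They are trivial for $\fs=0$.

Let $\mathcal N$ be the nerve of the cover of $Y(\epsilon)$ by the convex sets $U_v(\epsilon)$. An equivariant partition of unity gives an equivariant map $Y(\epsilon)\to\mathcal N$ which is a homotopy equivalence. By (Z) and the nonemptiness of $\Min(\Sigma)$, the simplices of $\mathcal N$ are exactly the nonempty commuting subsets $\Sigma\subset\cL$.

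The map $\Sigma\mapsto\Min(\Sigma)$ is an equivariant, order reversing map to the poset $\cF$. For each $F$, the simplices with $\Min(\Sigma)\supset F$ are the faces of the single simplex $\cL^F$. By Quillen's fiber lemma, the map is a homotopy equivalence. So we may replace $Y(\epsilon)$ by the order complex of $\cF$.

The cells of this complex are chains in $\cF$. By (M), the set $\mathcal C_F$ of chains with smallest member $F$ has at most $C$ elements. Group the orbits of cells by their smallest member and use Shapiro's lemma to get
\[
b_\Lambda(Y(\epsilon);\cE)\leq\sum_{F\in\Lambda\backslash\cF}b\big(\Lambda_F;\cE\otimes\IR[\mathcal C_F]\big).
\]
Apply the Hochschild-Serre spectral sequence of $\Lambda^F\to\Lambda_F\to\bar\Lambda_F$. By \eqref{poly} for $\Lambda^F$ and the inductive hypothesis \eqref{global} for $\bar\Lambda_F$, each term is at most $C\dim\cE\cdot\nu(F)$. Lemma \ref{volume} now gives \eqref{local}.

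For \eqref{global}, choose a maximal $1/2$-separated subset of $\Lambda\backslash(Y\setminus Y(\epsilon))$. By (P), it has at most $C\Vol(\Lambda\backslash Y)$ points. Add to the cover $\{U_v(\epsilon)\}$ the open balls of radius $1/2$ about all lifts of these points. The result is a cover of $Y$ by convex sets, so its nerve $\mathcal N'\supset\mathcal N$ is contractible.

If $U_v(\epsilon)$ meets such a ball $B(y,1/2)$, then $|v|_y<2\epsilon$, and $\exp v$ moves $y$ by less than $1$. So by (P), each ball meets at most $C$ members of the cover. Thus the simplices of $\mathcal N'$ outside $\mathcal N$ form at most $C\Vol(\Lambda\backslash Y)$ orbits. They have finite stabilizers, so each orbit contributes at most $\dim\cE$. Together with \eqref{local}, this proves \eqref{global}.
\end{proof}

\section{Arbitrary Universal Covers}\label{general}

We return to $M=\Gamma\backslash X$ and $G=\mathrm{Isom}(X)$. Let $G_0$ be the identity component of $G$, with $\fs$, $p$ and $A$ as in Lemma \ref{lattice}. Take $N=\dim G$. The adjoint action extends $p$ to a homomorphism $G\to\Aut(\fs)$, and $A\subset G_0$ is normal in $G$. Conjugation by $G$ preserves the Haar measures of $G_0$ and $\Inn(\fs)$, and hence a Haar measure $\mu$ of $A$.

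Since $G_0$ is open, $\Gamma_0:=\Gamma\cap G_0$ is a cocompact lattice in $G_0$. Put
\[
\Lambda:=p(\Gamma_0),\qquad\Gamma_A:=\Gamma\cap A,\qquad j:=[G:\Gamma G_0],\qquad a:=\mu(\Gamma_A\backslash A).
\]
The numbers $j$ and $a$ are finite. The group $p(\Gamma)$ normalizes $\Lambda$, so it preserves the sets $Y(t)$.

\subsection{Reduction to the Symmetric Space}

Fix $y_0\in Y$. For $x\in X$, push the probability measure $\psi(g^{-1}x)\,dg$ forward by $g\mapsto p(g)y_0$, and let $f(x)\in Y$ be the barycenter of the result. The map $f:X\to Y$ is continuous and $G$-equivariant. For an open $p(\Gamma)$-invariant set $Z\subset Y$, put
\[
M_Z:=\Gamma\backslash f^{-1}(Z)\subset M.
\]

\begin{lemma}\label{transfer}
There are constants $c_X$ and $C$ depending only on $X$ such that
\[
\Vol(M_Z)=c_X\,j\,a\,\Vol(\Lambda\backslash Z),\qquad b(M_Z)\leq Cj\,b_\Lambda\big(Z;H^*(\Gamma_A;\IR)\big).
\]
\end{lemma}

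\begin{proof}
The space $\Gamma\backslash G$ is a disjoint union of $j$ right translates of $\Gamma_0\backslash G_0$. The latter fibers over $\Lambda\backslash\Inn(\fs)$ with fibers of measure $a$. So for every $y\in Y$, the set $\{\Gamma g:p(g)y\in Z\}$ has measure equal to a fixed multiple of $ja\Vol(\Lambda\backslash Z)$. The first formula now follows from \eqref{unfold}.

The orbit map $G_0\to Y$ has a continuous section, because $Y$ is contractible. This section identifies $f$ with the projection $f^{-1}(y_0)\times Y\to Y$. Hence the $\Gamma$-map $(\mathrm{id},f):f^{-1}(Z)\to X\times Z$ is a homotopy equivalence. Since $\Gamma$ acts freely on $X$, we get $b(M_Z)=b_\Gamma(X\times Z;\IR)$.

By Illman's theorem \cite{Ill}, a smooth proper cocompact $G$-manifold is a finite $G$-CW complex. Fix such a structure on $X$, with cells $G/H_i\times D^{n_i}$ and $H_i$ compact. Filtering by skeleta gives
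\[
b(M_Z)\leq\sum_ib_\Gamma(G/H_i\times Z;\IR).
\]
The components of $G/H_i$ are $G_0$-orbits. They are all diffeomorphic to $G_0/(G_0\cap H_i)$, so their total Betti numbers are at most $C$. They fall into at most $j$ orbits under $\Gamma$. The stabilizer in $\Gamma$ of a component $O$ contains $\Gamma_0$ with finite index. So the contribution of $O$ is at most
\[
b_{\Gamma_0}(O\times Z;\IR)\leq b(O)\,b_{\Gamma_0}(Z;\IR)\leq b(O)\,b_\Lambda\big(Z;H^*(\Gamma_A;\IR)\big).
\]
The first inequality is the Serre spectral sequence; here $\Gamma_0$ acts trivially on $H^*(O)$ because $G_0$ is connected. The second is the spectral sequence of $\Gamma_A\to\Gamma_0\to\Lambda$.
\end{proof}

By Lemma \ref{lattice} and \eqref{poly}, the module $H^*(\Gamma_A;\IR)$ has dimension at most $2^N$. Proposition \ref{gromov} and Lemma \ref{transfer} therefore give
\begin{equation}\label{key}
b(M)\leq\frac Ca\Vol(M),\qquad b(M_{Y(\epsilon)})\leq\frac Ca\Vol(M_{Y(2\epsilon)}).
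\end{equation}
It remains to bound $a$ from below. Consider the neighborhoods of the identity
\[
A_R:=\{h\in A:d(hx,x)<R\text{ for all }x\in D\}.
\]

\begin{lemma}\label{covolume}
If $M_{\geq R}\neq\emptyset$, then $a\geq\mu(A_R)>0$. If $A$ is noncompact, then $\mu(A_R)\geq cR$ for all large $R$.
\end{lemma}

\begin{proof}
Lift a point of $M_{\geq R}$ to $gx$ with $x\in D$. Every nontrivial element of $g^{-1}\Gamma_Ag$ moves $x$ by at least $2R$. So $A_R$ injects into $g^{-1}\Gamma_Ag\backslash A$, which has measure $a$.

Now suppose that $A$ is noncompact. Let $U$ be a compact symmetric neighborhood of the identity generating $A$. Fix $x\in D$, and choose $d_0>0$ such that $U$ moves $x$ by at most $d_0$. The orbit $Ax$ is unbounded, so for each $i\geq1$ some word $h_i$ in $U$ satisfies
\[
4id_0\leq d(h_ix,x)\leq(4i+1)d_0.
\]
The sets $h_iU$ are disjoint, and at least $cR$ of them lie in $A_R$.
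\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Combine the first inequality in \eqref{key} with Lemma \ref{covolume}.
\end{proof}

\subsection{Non Uniformly Discrete Sequences}

There are two cases, according to whether $A$ is compact.

\begin{proposition}\label{noncompact}
If $A$ is noncompact, then $\beta_k^{(2)}(X)=0$ for all $k$. Moreover, $b(M)\leq C\Vol(M)/R$ whenever $R\geq C$ and $M_{\geq R}\neq\emptyset$.
\end{proposition}

\begin{proof}
The inequality follows from \eqref{key} and Lemma \ref{covolume}.

The group $\Gamma_A$ is an infinite amenable normal subgroup of $\Gamma_0$. By the theorem of Cheeger and Gromov \cite[Theorem 7.2]{LuckBook}, all $L^2$-Betti numbers of $\Gamma_0$ vanish. Let $O$ be a component of some $G/H_i$, as in the proof of Lemma \ref{transfer}. Consider the Serre spectral sequence of $E\Gamma_0\times_{\Gamma_0}O\to B\Gamma_0$ with coefficients in the group von Neumann algebra. Its $E^2$ terms have dimensions $b^{(2)}_r(\Gamma_0)b_q(O)=0$. So the $\Gamma_0$-space $O$ has vanishing $L^2$-Betti numbers.

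This vanishing passes to finite index overgroups and to induced spaces \cite[Theorem 6.54]{LuckBook}, so it holds for each $\Gamma$-space $G/H_i$. By additivity of the von Neumann dimension over the cells, it holds for $X$. These $L^2$-Betti numbers agree with the analytic ones by the $L^2$-Hodge-de Rham theorem \cite[Chapter 1]{LuckBook}.
\end{proof}

\begin{proposition}\label{compact}
If $A$ is compact, there are constants $\epsilon_1,R_0,C_0$ depending only on $X$ such that $V=M_{Y(\epsilon)}$ satisfies \eqref{thinhyp} whenever $M_{\geq R_0}\neq\emptyset$.
\end{proposition}

\begin{proof}
Since $A$ is compact, $p$ is proper on $G_0$. So the set of $h\in G_0$ such that $p(h)=\exp v$, with $|v|_y\leq2\epsilon$ for some $y\in f(D)$, is compact. It contains $A$. Choose $R_0>1$ so that its elements move each point of $D$ by less than $2R_0$. Translating by $G$, we draw two conclusions. First, $M_{Y(2\epsilon)}\subset M_{<R_0}$. Second, if $M_{\geq R_0}\neq\emptyset$, then $\Gamma_A$ is trivial and $a=\mu(A)$. In that case \eqref{key} gives $b(V)\leq C_0\Vol(M_{<R_0})$.

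It remains to find $\epsilon_1$ with $M_{<\epsilon_1}\subset V$. Choose a neighborhood $U$ of the identity in $G_0$ such that each $h\in U$ has $p(h)=\exp v$ with $|v|_y<\epsilon$ for all $y\in f(D)$. The set of elements of $G$ moving some point of $D$ by at most $1$ is compact. So there is $m$ such that among any $m+1$ of its elements, two satisfy $h_1^{-1}h_2\in U$. Choose $\epsilon_1$ with $2m\epsilon_1<1$, so small that subsets of $X$ of diameter at most $2m\epsilon_1$ have a canonical center of mass.

Suppose that $1\neq\gamma\in\Gamma$ moves $gx$ by less than $2\epsilon_1$, where $x\in D$. Then $g^{-1}\gamma^ig\in U$ for some $1\leq i\leq m$. We have $\gamma^i\neq1$, since otherwise $\gamma$ would fix the center of mass of the orbit of $gx$. Thus $\gamma^i$ is a nontrivial element of $\Gamma_0$. As $\Gamma_A$ is trivial, $p(\gamma^i)=\exp v$ with $0<|v|_{f(gx)}<\epsilon$. Hence $f(gx)\in Y(\epsilon)$, as required.
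\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
If $A$ is noncompact, both assertions follow from Proposition \ref{noncompact}. Suppose that $A$ is compact. By Propositions \ref{compact} and \ref{thickprop}, whenever $R\geq C$ and $\rho(M_l,R)<1$,
\begin{equation}\label{final}
\tau(R/4)-C\rho(M_l,R)-\frac C{\log R}\leq\tilde b_k(M_l)\leq\tau(\sqrt R)+C\rho(M_l,R)+\frac CR.
\end{equation}
Let $l\to\infty$ and then $R\to\infty$. By \eqref{tau}, we obtain $\tilde b_k(M_l)\to\beta_k^{(2)}(X)$.

Knowing this, let $l\to\infty$ in the left inequality of \eqref{final} with $R$ fixed. Together with \eqref{tau}, this shows that for all large $r$,
\[
0\leq\tau(r)-\beta_k^{(2)}(X)\leq\frac C{\log r}.
\]
Substituting back into \eqref{final} gives the quantitative estimate.
\end{proof}

\section{Negative Ricci Curvature}\label{negative}

Theorem \ref{ricci} follows from Theorem \ref{main} and the next proposition, in which no compact quotient is assumed. The method is that of Donnelly and Xavier \cite{DX}, in the form used in \cite{DS1}. In nonpositive curvature, Jost and Xin \cite{JX} obtained vanishing for $\delta\geq4k^2$. The gain here comes from using the upper bound on the principal curvatures of spheres inside the Riccati equation.

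\begin{proposition}\label{vanishing}
Let $X^n$ be complete, simply connected and without focal points. Assume that $\sec_g\geq-1$ and $-Ric_g\geq\delta g$ with $\delta>0$. If $2k\leq\delta$, then $X$ has no nonzero $L^2$-harmonic forms of degree $k$ or $n-k$.
\end{proposition}

\begin{proof}
Let $r$ be the distance from a point $o$. Let $h$ and $H$ be the second fundamental form and the mean curvature of the spheres about $o$. The absence of focal points gives $h\geq0$, and the curvature bound gives $h\leq\coth r$. Hence $|h|^2\leq H\coth r$. The Riccati equation $\partial_rH+|h|^2=-Ric(\partial_r,\partial_r)$ then yields
\[
\partial_r(H\sinh r)\geq\delta\sinh r.
\]
Since $H\sinh r\to n-1\geq\delta$ as $r\to0$, we conclude that $H\geq\delta\coth r$.

Let $\alpha$ be an $L^2$-harmonic $k$-form. It is closed and coclosed. If $\hat h$ denotes the extension of $h$ to forms as a derivation, the Price identity \cite[Section 2]{DS1} reads
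\[
\int_{B_R(o)}\Big(\frac H2|\alpha|^2-\langle\hat h\alpha,\alpha\rangle\Big)=\int_{\partial B_R(o)}\Big(\frac12|\alpha|^2-|\iota_{\partial_r}\alpha|^2\Big).
\]
We have $\langle\hat h\alpha,\alpha\rangle\leq\coth r\,(k|\alpha|^2-|\iota_{\partial_r}\alpha|^2)$. So the integrand on the left is at least
\[
(\delta/2-k)|\alpha|^2+|\iota_{\partial_r}\alpha|^2.
\]
The right side tends to zero along some sequence $R\to\infty$, because $\alpha\in L^2$. If $2k<\delta$, it follows that $\alpha=0$. If $2k=\delta$, then $k\geq1$ and $\iota_{\partial_r}\alpha=0$ for every choice of $o$. Every unit tangent vector is radial for some $o$, so again $\alpha=0$. The Hodge star gives the statement in degree $n-k$.
\end{proof}

\begin{remark}
The threshold $2k$ in Proposition \ref{vanishing} is sharp. For $k\geq1$, $n=2k+1$ and any $a>1$, Anderson \cite{And} constructed a complete simply connected manifold with $-a^2\leq\sec\leq-1$ which carries nonzero $L^2$-harmonic $k$-forms. After rescaling, it satisfies the curvature hypotheses with $\delta=2k/a^2$.
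\end{remark}

\begin{remark}\label{caveat}
The comparison argument in Section 3 of the arXiv version of \cite{DS1} uses the inequality $|h|^2\leq H^2$. This is clear when $h$ is semidefinite, but we have not been able to justify it assuming only the absence of conjugate points. Both Theorem \ref{DS} and \cite[Theorem 122]{DS1} rest on that comparison. No result proved in this paper uses it. For any $X$ admitting a BS-convergent sequence, Theorem \ref{main} shows unconditionally that $\tilde b_k$ tends to zero along one such sequence if and only if it does so along all of them, and that this happens exactly when $\beta_k^{(2)}(X)=0$.
\end{remark}

\end{document}
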